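# Choosing points on smooth hypersurfaces and on plane curves of degree at least four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Farb's conjecture that one cannot continuously choose a point on every smooth hypersurface of degree $d\ge3$ in $\mathbb{CP}^N$. For plane curves of degree $d\ge4$, we prove that one cannot continuously choose $n$ distinct points for any $n\ge1$. We also classify the sections of the universal curve over every finite cover of $\mathcal M_{g,r}$ for $g\ge3$. In particular, the Birman exact sequence does not virtually split in genus three, the last open case.

## 1. Introduction

Let $U_{d,N}$ be the space of smooth hypersurfaces of degree $d$ in $\mathbb{CP}^N$, and let $E_{d,N}\to U_{d,N}$ be the universal hypersurface. An *$n$-multisection* is a continuous choice of $n$ distinct unordered points on each fibre. Farb asked when one exists [F, Question 3.1]. He noted that even the case $n=1$ was open, and made the following conjecture.

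**Conjecture** ([F, Conjecture 3.2], "You can't choose a point"). For $d\ge3$ and $N\ge2$, the bundle $E_{d,N}\to U_{d,N}$ has no continuous section.

### Previous results

To my knowledge, the earlier results on continuous multisections of these bundles all concern plane cubics. W. Chen [WC] proved that in this case $9\mid n$. Banerjee and Chen [BC] excluded $n=18$, proved uniqueness for $n=9$, and constructed new multisections. Yao [Y] proved uniqueness for $n=27$.

For general $(d,N)$, it is well known that an *algebraic* multisection has degree divisible by $d$; see [HKM]. The proof takes closures across the singular fibres, so it does not apply to continuous multisections.

The parallel problem for moduli of curves concerns the Birman sequence of a closed surface $S$ of genus $g$:
$$1\to\pi_1(S)\to \operatorname{Mod}(S,*)\to \operatorname{Mod}(S)\to1.$$
Does it split over a finite-index subgroup [LC2, Problem 1.4]? It does for $g=2$. L. Chen and Salter [CS], repairing an argument of Mess, proved that it does not for $g\ge4$. For $g=3$, Luo and Watanabe [LW] excluded the subgroups that contain the Johnson kernel. With marked points, L. Chen [LC1] classified the sections over the whole pure mapping class group, proving a conjecture of Hain.

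### New results

**Theorem A.** *Let $d\ge2$ and $N\ge1$. Suppose one can continuously choose $n$ unordered points, not necessarily distinct, on every smooth hypersurface of degree $d$ in $\mathbb{CP}^N$. Then $d\mid n$. In particular, Farb's conjecture is true.*

*Conversely, such a choice exists for every multiple $n$ of $d$ with $n\ge d(d+1)^{N-1}$.*

**Theorem B.** *For $d\ge4$, the universal smooth plane curve of degree $d$ has no continuous section over any finite cover of $U_{d,2}$. In particular, it has no $n$-multisection for any $n\ge1$.*

A *lift* of a homomorphism to $\operatorname{Mod}(S)$ will mean a homomorphism to $\operatorname{Mod}(S,*)$ that covers it.

**Theorem C.** *Let $g\ge3$ and $r\ge0$, and let $\Gamma$ have finite index in $\operatorname{PMod}(S;x_1,\dots,x_r)$. Up to conjugation by $\pi_1(S)$, every lift of $\Gamma\to\operatorname{Mod}(S)$ is one of the $r$ maps that forget all but one marked point. In particular, the Birman sequence does not virtually split in genus three.*

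Theorem B answers Farb's question completely for plane curves of degree at least four. It does not follow formally from [CS], even when $d\ge5$, because a lift need not factor through the monodromy group. For $N\ge3$ and $d\mid n$, we do not decide whether $n$ *distinct* points can be chosen.

### Method

The key idea of [WC] is to restrict a section to the projective orbit of the Fermat curve. The group has finite fundamental group, while the stabilizer acts on the fibre in a way that no section can respect.

For Theorem A, we apply this idea to a torus in the orbit of the Fermat hypersurface. The diagonal symmetries give a relation in cohomology modulo $d$. Finiteness of $\pi_1(\mathrm{PGL}_{N+1})$ kills all but one term of its trace.

For Theorem B there is an obstacle: the stabilizer can disappear on a finite cover. We overcome this with Theorem 3.1, which says that a lift defined on a finite-index subgroup extends to the whole group. The Fermat obstruction then applies.

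## 2. Proof of Theorem A

Write $\pi:E\to U$ for the universal hypersurface, and let $f\mapsto z_1(f)+\dots+z_n(f)$ be a continuous choice of points.

**A trace map.** Let $R=\mathbb Z$ or $\mathbb Z/d$. The spaces $K(R,k)$ can be taken to be topological abelian groups, with cup products represented by bilinear maps [Mc]. For $y:E\to K(R,k)$, put
$$\tau(y)(f)=\sum_i y(z_i(f)).$$
This defines an additive map $\tau:H^*(E;R)\to H^*(U;R)$ satisfying
$$\tau(1)=n,\qquad \tau(y\cdot\pi^*w)=\tau(y)\cdot w. \tag{1}$$
The construction commutes with reduction modulo $d$ and with restriction to subspaces of $U$.

**A torus in the Fermat orbit.** Let
$$B=\{x_0^d+a_1x_1^d+\dots+a_Nx_N^d:\ |a_i|=1\}\cong(S^1)^N.$$
We claim that $H^k(U;\mathbb Z)\to H^k(B;\mathbb Z)$ is zero for $k>0$.

Precompose the inclusion $B\to U$ with the map that raises each $a_i$ to the power $d(N+1)$. The composite factors through the Fermat orbit map, by way of
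$$B\to \mathrm{PGL}_{N+1}(\mathbb C),\qquad a\mapsto\operatorname{diag}(1,a_1^{N+1},\dots,a_N^{N+1}).$$
This last map is a pointwise product of $N$ loops. Each is null-homotopic, since $\pi_1(\mathrm{PGL}_{N+1}(\mathbb C))=\mathbb Z/(N+1)$. So the composite is null-homotopic. The power map is injective on $H^*(B;\mathbb Z)$, and the claim follows.

In particular, for $c=c_1(\mathcal O(1))\in H^2(E;\mathbb Z)$,
$$\tau(c^k)|_B=0\qquad(k\ge1). \tag{2}$$

**A relation modulo $d$.** From now on we use coefficients $\mathbb Z/d$ and omit pullbacks from the notation. Let $\alpha_i\in H^1(B)$ be the class of the function $a_i$. Put $a_0=1$ and $\alpha_0=0$. Define
$$P=\Big\{(a,x)\in B\times S^{2N+1}:\ \sum_{i=0}^N a_ix_i^d=0\Big\},\qquad Q=P/\mu_d,$$
where the $d$-th roots of unity act on $x$ by scalars. Then $q:Q\to E|_B$ is an oriented circle bundle. The covering $P\to Q$ has a class $u\in H^1(Q)$, which restricts to the standard generator on each fibre of $q$.

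The functions $y_i=a_ix_i^d$ are defined on $Q$. They sum to zero and never vanish simultaneously. Hence the open sets
$$Q_i=\{y_i\notin\mathbb R_{\ge0}\},\qquad 0\le i\le N,$$
cover $Q$.

Over $Q_i$, the covering $P$ is obtained by extracting a $d$-th root of $y_i/a_i$. The function $y_i$ has a continuous logarithm there. So $u+\alpha_i$ vanishes on $Q_i$ and comes from $H^1(Q,Q_i)$. The usual relative cup product argument gives
$$u(u+\alpha_1)\cdots(u+\alpha_N)=0. \tag{3}$$

Put $\varepsilon=d/2$ if $d$ is even and $\varepsilon=0$ if $d$ is odd. The line bundle associated with the covering $P\to Q$ is the pullback of $\mathcal O(\pm1)$. The cohomology ring of $B\mu_d$ [H, Example 3.41] therefore gives $u^2=\varepsilon c$.

Expand (3) as
$$u\,\alpha_1\cdots\alpha_N+\sum_{j\ge2}u^jw_j=0,\qquad w_j\in H^{N+1-j}(B).$$
Integration along the fibre of $q$ sends $u^{2k}$ to $0$ and $u^{2k+1}$ to $\varepsilon^kc^k$. Thus
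$$\alpha_1\cdots\alpha_N+\sum_{k\ge1}\varepsilon^kc^k\,w_{2k+1}=0\quad\text{in }H^N(E|_B).$$
Apply $\tau$. By (1) and (2), we obtain $n\,\alpha_1\cdots\alpha_N=0$. The class $\alpha_1\cdots\alpha_N$ generates $H^N(B)\cong\mathbb Z/d$, so $d\mid n$.

**The converse.** Let $e\ge(d+1)^{N-1}$. Put $e_i=(d+1)^{i-1}$ for $1\le i<N$, and $e_N=e$. Consider the degree $e$ map
$$\mathbb{CP}^1\to\mathbb{CP}^N,\qquad t\mapsto[1:t^{e_1}:\dots:t^{e_N}].$$
Distinct monomials of degree $d$ pull back to distinct powers of $t$. So every nonzero form $f$ of degree $d$ pulls back to a nonzero binary form of degree $de$. The images of its roots are $de$ points on $\{f=0\}$ that vary continuously with $f$. ∎

## 3. The extension theorem

### Conventions and standard facts

Curves are essential simple closed curves, taken up to isotopy. Marked points are treated as punctures. We write $T_a$ for the Dehn twist about $a$, with a fixed handedness. When we restrict a mapping class to a subsurface, we ignore boundary twists. "For divisible $k$" means for all positive multiples of some positive integer.

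The *canonical reduction system* $\operatorname{CRS}(f)$ consists of the $f$-periodic curves that are crossed by no $f$-periodic curve. We use the following facts [BLM, I, FM].

- **(R1)** $\operatorname{CRS}(f)$ is a multicurve. It is unchanged by taking powers and is preserved by the centralizer of $f$. For a multitwist it is the support.
- **(R2)** Some power of $f$ preserves each complementary component of $\operatorname{CRS}(f)$ and acts there as the identity or as a pseudo-Anosov class. The centralizer of a pseudo-Anosov class is virtually cyclic.
- **(R3)** Suppose $f$ preserves an essential subsurface and acts there as a nonzero power of the twist about a nonperipheral curve $c$. Then $c\in\operatorname{CRS}(f)$.

Let $A$ be the Artin group of type $D_4$. It has generators $t_0,t_1,t_2,t_3$ and relations
$$t_0t_it_0=t_it_0t_i,\qquad t_it_j=t_jt_i\qquad(1\le i,j\le3). \tag{4}$$

**Theorem 3.1.** *Let $S$ be a closed surface of genus at least two, and let $\rho:G\to\operatorname{Mod}(S)$ be a homomorphism. Fix a conjugacy class in $G$, whose elements we call meridians. Suppose each meridian $t$ maps to the twist about a nonseparating curve $a(t)$. Assume:*

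1. *Each meridian $t$ commutes with an element $g\in G$ such that $\rho(g)$ is pseudo-Anosov on $S\setminus a(t)$.*
2. *There are meridians $t_0,\dots,t_3$ satisfying (4) whose four curves are distinct.*
3. *$G$ is generated by a set $X$ of meridians, any two of which either commute or form an ordered pair conjugate to $(t_0,t_1)$.*

*If $\Gamma\le G$ has finite index, then every lift $\sigma:\Gamma\to\operatorname{Mod}(S,*)$ of $\rho|_\Gamma$ extends to a lift of $\rho$.*

We first describe the lifts of powers of meridians. This use of reduction systems follows [LC2, CS].

**Lemma 3.2.** *Let $t$ be a meridian and $a=a(t)$. For divisible $k$, either*
$$\sigma(t^k)=T_{\tilde a}^k\qquad\text{or}\qquad\sigma(t^k)=T_{a'}^pT_{a''}^q\quad(p+q=k,\ pq\ne0). \tag{5}$$
*All the curves in (5) become $a$ when $*$ is forgotten. In the second case, $a'$ and $a''$ bound an annulus whose only marked point is $*$.*

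In the second case we say that the lift is *doubled*.

*Proof.* Take $g$ as in hypothesis 1. For divisible $k$, the elements $x=\sigma(t^k)$ and $y=\sigma(g^k)$ commute and preserve each curve and each complementary component of $C=\operatorname{CRS}(x)$. We may also assume that $x$ itself has the form described in (R2).

A curve of $C$ remains essential in $S$, where it is periodic under $\rho(g)$. It therefore becomes $a$. So $C$ is empty, or is one curve, or is two curves bounding an annulus containing $*$.

Suppose $x$ is pseudo-Anosov on a complementary component $V$. Then $V$ is not the once-punctured annulus, so forgetting $*$ turns $V$ into $S$ or $S\setminus a$. By (R2), a nonzero power of $y$ agrees on $V$ with a power of $x$. It follows that a nonzero power of $\rho(g)$ is trivial on $S\setminus a$, a contradiction.

Hence $x$ is a multitwist supported on $C$. Its exponents sum to $k$ because it projects to $T_a^k$. ∎

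## 4. Rigidity on a torus with three marked points

Let $\Sigma$ be a torus, and put
$$P_3=\operatorname{PMod}(\Sigma;x_1,x_2,x_3),\qquad P_4=\operatorname{PMod}(\Sigma;x_1,x_2,x_3,*).$$

**Proposition 4.1.** *Let $\Lambda\le P_3$ have finite index, and let $\theta:\Lambda\to P_4$ be a homomorphic section of the map that forgets $*$. Suppose that, for every nonseparating curve $a$ and divisible $k$, the element $\theta(T_a^k)$ has one of the forms (5).*

*Then no lift is doubled. Moreover, if $i(a,b)=1$, then*
$$i(\tilde a,\tilde b)=1\qquad\text{and}\qquad\widetilde{T_a(b)}=T_{\tilde a}(\tilde b).$$

*Proof.* **Step 1: how $*$ moves when a marked point is pushed.** Fix $i$ and write $\{i,j,l\}=\{1,2,3\}$. Let
$$F=\Lambda\cap\pi_1(\Sigma\setminus\{x_j,x_l\},x_i)$$
be the intersection of $\Lambda$ with the subgroup that pushes $x_i$. It has finite index in that subgroup and is normal in $\Lambda$.

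We define two homomorphisms $h_0,h:F\to H_1(\Sigma;\mathbb Z)$. Let $h_0(f)$ be the class of the loop along which $x_i$ is pushed. To define $h(f)$, apply $\theta$ and then forget $x_i$ and $x_l$. The result becomes trivial when $*$ is also forgotten. So it is a push of $*$ along a loop in $\Sigma\setminus\{x_j\}$, and we let $h(f)$ be the class of that loop. Both maps are $\Lambda$-equivariant, where $\Lambda$ acts on $F$ by conjugation.

Identify $\Sigma$ with $\mathbb R^2/\mathbb Z^2$ so that $x_1,x_2,x_3$ are $2$-torsion points. A suitable power $M$ of a hyperbolic matrix in $\mathrm{SL}_2(\mathbb Z)$ fixes these points, lies in $\Lambda$, and has an eigenvalue $\lambda>1$. Choose a nonzero linear form $\ell$ on $H_1(\Sigma;\mathbb R)$ with $\ell M=\lambda\ell$. Since $\lambda$ is irrational, $\ell$ is injective on $H_1(\Sigma;\mathbb Z)$.

Let $Z^\circ$ be the finite cover of $\Sigma\setminus\{x_j,x_l\}$ corresponding to $F$. Let $Z$ be the closed surface obtained by filling its punctures. Since $M$ normalizes $F$, it has a lift $\widetilde M$ to $Z$ fixing the base point. This lift is Anosov or pseudo-Anosov, with orientable foliations and dilatation $\lambda$.

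By equivariance, $\ell h_0$ and $\ell h$ lie in the $\lambda$-eigenspace of $\widetilde M^*$ on
$$\operatorname{Hom}(F,\mathbb R)=H^1(Z^\circ;\mathbb R).$$
The map $\widetilde M$ permutes the finitely many classes of loops around punctures. So both cohomology classes vanish on these loops and come from $H^1(Z;\mathbb R)$.

For a pseudo-Anosov map with orientable foliations, the eigenvalue on $H^1$ whose modulus is the dilatation is simple [M2, Theorem 5.3]. This is also clear for an Anosov map of a torus. As $\ell h_0\ne0$, there is a real number $m_i$ such that
$$\ell h=m_i\,\ell h_0. \tag{6}$$

**Step 2: the point $*$ follows one marked point.** Call three disjoint nonseparating curves a *triple* if they cut $\Sigma$ into three annuli, each containing one of $x_1,x_2,x_3$. By (R1), the supports of the three lifted multitwists are disjoint. They consist of parallel curves in $\Sigma$. As there are four marked points, at most one of the three lifts is doubled.

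Fix a triple, and let $b,b'$ bound the annulus containing $x_i$. For divisible $k$, the element $f=T_b^kT_{b'}^{-k}$ lies in $F$. It pushes $x_i$ around the core $k$ times, so $h_0(f)\neq0$. By (6), $m_i\ne0$ if and only if $h(f)\ne0$.

We compute $h(f)$. Start at $x_j$ and go once around $\Sigma$ across the parallel curves, meeting the lift of $b$ before the lift of $b'$. The exponents of $\theta(f)$ that we meet form one of the sequences
$$(k,-k),\qquad(p,q,-k),\qquad(k,-p,-q),$$
where $p+q=k$ and $pq\ne0$. Let $v$ be the sum of the exponents met before reaching the annulus that contains $*$.

After $x_i$ and $x_l$ are forgotten, the curves met before $*$ become isotopic to each other, and so do the curves met after $*$. Thus $\theta(f)$ becomes the $v$-th power of a push of $*$ around the core. In each of the three sequences, every proper nonempty initial sum is nonzero. So $m_i\neq0$ exactly when $*$ lies between the first and last curves of $\theta(f)$.

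The set $I=\{i:m_i\ne0\}$ does not depend on the triple. We have shown that it can be read off from any triple:

- If no lift is doubled, then $I=\{i\}$, where $x_i$ lies in the same annulus as $*$.
- If a lift is doubled, then $I$ consists of the indices of the two annuli adjacent to that curve.

Any nonseparating curve belongs to a triple in which its adjacent annuli contain $x_1,x_2$. It also belongs to one in which they contain $x_1,x_3$. Hence no lift is doubled. After renumbering, $I=\{1\}$, so $*$ lies with $x_1$ for every triple.

We record a consequence. Let $V\subset\Sigma$ be an annulus with nonseparating core that contains $x_2,x_3$ but not $x_1$. Its boundary extends to a triple. So the lifts of its boundary curves bound an annulus $\widetilde V$ whose marked points are exactly $x_2,x_3$. Forgetting $*$ identifies $\widetilde V$ with $V$.

$(\dagger)$ *The lift of a nonseparating curve in $V$ is the corresponding curve in $\widetilde V$.*

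For the boundary curves this is the definition of $\widetilde V$. The lift of any other such curve misses $\partial\widetilde V$ by (R1). It projects to a nonperipheral curve of $V$, so it lies in $\widetilde V$.

**Step 3: lifting a spine.** Let $\Theta\subset\Sigma$ be a graph with vertices $x_2,x_3$ and three edges $e_1,e_2,e_3$ joining them, whose complement is a disc containing $x_1$. For $j\neq l$, a thin neighbourhood $V_{jl}$ of $e_j\cup e_l$ is an annulus of the kind just considered. So $e_j$ and $e_l$ determine arcs in $\widetilde V_{jl}$ with disjoint interiors.

We claim that the arc obtained from $e_j$ is independent of $l$, up to isotopy relative to all four marked points. Let $\delta_j$ bound a disc neighbourhood of $e_j$. The element $\theta(T_{\delta_j}^k)$ commutes with powers of the twists about the two components of $\partial\widetilde V_{jl}$. It therefore preserves $\widetilde V_{jl}$. Since $*\notin\widetilde V_{jl}$, it acts there as the $k$-th power of the twist about the copy of $\delta_j$.

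By (R3), the copies of $\delta_j$ for the two values of $l$ both belong to $\operatorname{CRS}(\theta(T_{\delta_j}^k))$. Hence they are disjoint. Each bounds a disc whose marked points are exactly $x_2,x_3$, so they are isotopic. Such a disc contains a unique arc joining $x_2$ to $x_3$, which proves the claim.

We now have three arcs $\tilde e_1,\tilde e_2,\tilde e_3$ that are pairwise disjoint up to isotopy. Realize them disjointly, for example by geodesics. They form a graph that becomes isotopic to $\Theta$ when $*$ is forgotten. After moving $\Theta$ by an isotopy fixing $x_1,x_2,x_3$, we may therefore assume that $\Theta$ misses $*$ and that $V_{jl}=\widetilde V_{jl}$ for all three pairs.

Let $\Theta'$ be a small displacement of $\Theta$ that misses the marked points. Each of its three cycles lies in one of the $V_{jl}$. By $(\dagger)$, each cycle is its own lift.

A thin neighbourhood of $\Theta'$ is a one-holed torus containing none of the four marked points. In it, the three cycles pairwise have intersection number one. They can be labelled $a$, $b$, $T_a(b)$. The proposition thus holds for this pair $(a,b)$.

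Finally, $P_3$ acts transitively on ordered pairs of curves meeting once, because the complement of a neighbourhood of such a pair is a disc with three marked points. So every such pair arises from some choice of $\Theta$ and $\Theta'$. ∎

## 5. Proof of the extension theorem

We recall the relation between $A$ and the three-holed torus. Let $a_1,a_2,a_3$ be disjoint curves, each meeting a curve $a_0$ once. A regular neighbourhood $Y$ of their union is a torus with three boundary curves $c_1,c_2,c_3$.

The centre of $A$ is generated by $z=(t_0t_1t_2t_3)^3$. Under $t_i\mapsto T_{a_i}$, the element $z$ maps to $T_{c_1}T_{c_2}T_{c_3}$; this is the star relation. If the boundary curves are regarded as punctures, the same map induces an isomorphism
$$A/\langle z\rangle\cong P_3. \tag{7}$$
See [Ge] and [So, Theorem 1].

We return to the setting of Theorem 3.1.

**Proposition 5.1.** *No meridian has a doubled lift. Write $\tilde a(t)$ for the curve in (5), and put $\hat t=T_{\tilde a(t)}$. If $(s,t)$ is conjugate to $(t_0,t_1)$, then*
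$$\hat s\hat t\hat s=\hat t\hat s\hat t\qquad\text{and}\qquad\widehat{sts^{-1}}=\hat s\,\hat t\,\hat s^{-1}.$$

*Proof.* Any conjugate of the quadruple in hypothesis 2 satisfies the same hypothesis. Keeping $\sigma$ fixed, we may therefore assume $(s,t)=(t_0,t_1)$. Every meridian occurs as the first entry of such a pair. The quadruple defines a homomorphism $A\to G$, which we omit from the notation.

Put $a_i=a(t_i)$. These curves are distinct, so (4) forces the intersection pattern above [FM, §§3.3, 3.5]. Each $c_i$ is essential in $S$, since otherwise two of $a_1,a_2,a_3$ would be isotopic.

Choose $k$ so that $x=\sigma(z^k)$ is defined and has the form described in (R2). Put $C=\operatorname{CRS}(x)$. Let $A'\le A$ consist of the elements that

- map into $\Gamma$,
- act through $\sigma$ preserving each curve of $C$ and each of its sides, and
- have exponent sum divisible by $12k$.

Since $z$ is central, (R1) shows that $A'$ has finite index. Since $z$ has exponent sum $12$, we have $A'\cap\langle z\rangle\subset\langle z^k\rangle$.

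After $*$ is forgotten, every curve of $C$ is fixed by a power of each $T_{a_i}$. It is therefore disjoint from each $a_i$. So we can isotope $Y$ in $S$ into a complementary component $W$ of $C$. The group $A'$ acts on $W$ through $\sigma$. After forgetting $*$, this is the action given by the twists in $Y\subset W$.

This action is not virtually cyclic, because it contains powers of both $T_{a_0}$ and $T_{a_1}$. It commutes with $x|_W$, so $x|_W$ is trivial by (R2). Hence $(T_{c_1}T_{c_2}T_{c_3})^k$ is trivial on $W$ with $*$ forgotten. All its exponents are positive, so each $c_i$ is peripheral there. We may thus take $Y=W$ as subsurfaces of $S$.

Let $t$ be any conjugate of $t_0$ by an element of $A$. The curves of $\partial W$ are periodic under the lifted powers of $t$. So the support in (5) is disjoint from $\partial W$. It projects to the nonperipheral curve $a(t)$ of $Y$, and hence lies in $W$.

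If $*\notin W$, that support is the single curve $a(t)\subset W$. The assertions follow at once.

If $*\in W$, the action on $W$ is a homomorphism $A'\to P_4$. It kills $A'\cap\langle z\rangle$, because $x|_W$ is trivial. By (7), it descends to a section $\theta:\Lambda\to P_4$ over a finite-index subgroup of $P_3$. Every nonseparating twist in $P_3$ is the image of a conjugate of $t_0$. So the hypothesis of Proposition 4.1 holds, and that proposition gives the assertions. ∎

**Lemma 5.2.** *An element of $\pi_1(S)\le\operatorname{Mod}(S,*)$ that commutes with every $\hat t$ is trivial.*

*Proof.* The subsurface filled by all the curves $a(t)$ is invariant under $\rho(G)$. By hypothesis 1, any essential boundary curve of it must be $a(t_0)$. This is impossible, since $a(t_1)$ crosses $a(t_0)$. So the curves $a(t)$ fill $S$.

Every curve in $(S,*)$ remains essential in $S$, so the curves $\tilde a(t)$ fill $(S,*)$. A mapping class that fixes all of them has finite order. The group $\pi_1(S)$ is torsion-free. ∎

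*Proof of Theorem 3.1.* Let $(s,t)$ be conjugate to a pair of elements of $X$. We claim that
$$\widehat{s^{e}ts^{-e}}=\hat s^{\,e}\,\hat t\,\hat s^{-e}\qquad(e=\pm1). \tag{8}$$

If $s$ and $t$ commute, then powers of $\hat s$ and $\hat t$ commute. Their curves are then disjoint, which gives (8).

Otherwise, Proposition 5.1 gives (8) for $e=1$. The proposition also applies to $(t,s)$, which is the conjugate of $(s,t)$ by $sts$. Since $s^{-1}ts=tst^{-1}$, we get
$$\widehat{s^{-1}ts}=\hat t\,\hat s\,\hat t^{-1}=\hat s^{-1}\,\hat t\,\hat s.$$
This proves (8).

For a word $w$ in $X^{\pm1}$, let $\hat w$ be the product obtained by replacing each letter $s^{\pm1}$ by $\hat s^{\pm1}$. We show by induction on the length of $w$ that
$$\widehat{wtw^{-1}}=\hat w\,\hat t\,\hat w^{-1} \tag{9}$$
for every $t\in X$. To pass from $w$ to $ws^e$, apply (8) to the pair $(wsw^{-1},wtw^{-1})$ and use the inductive hypothesis for both entries. Every meridian is conjugate to an element of $X$, so (9) then holds for every meridian $t$.

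If $w$ represents $1\in G$, then $\hat w$ lies in $\pi_1(S)$. By (9) it commutes with every $\hat t$, so it is trivial by Lemma 5.2. Therefore $w\mapsto\hat w$ defines a lift $\hat\sigma:G\to\operatorname{Mod}(S,*)$.

Finally, let $\gamma\in\Gamma$. Conjugating $\sigma(t^k)=\hat t^{\,k}$ by $\sigma(\gamma)$ gives
$$\sigma(\gamma)\,\hat t\,\sigma(\gamma)^{-1}=\widehat{\gamma t\gamma^{-1}}.$$
By (9), the element $\sigma(\gamma)^{-1}\hat\sigma(\gamma)\in\pi_1(S)$ commutes with every $\hat t$. Hence $\hat\sigma|_\Gamma=\sigma$. ∎

## 6. Proofs of Theorems B and C

### Plane curves

Let $d\ge4$ and $G=\pi_1(U_{d,2})$, and let $\rho:G\to\operatorname{Mod}(S)$ be the monodromy. As meridians we take the positive loops around smooth points of the discriminant. They form one conjugacy class, because the discriminant is irreducible. They map to nonseparating twists by the Picard–Lefschetz theorem. We check the hypotheses of Theorem 3.1.

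**Hypothesis 1.** Let $\Delta^\circ$ be the smooth part of the discriminant. It parametrizes curves whose only singularity is one node. The boundary of a tubular neighbourhood of $\Delta^\circ$ is an oriented circle bundle. Its fibre is a meridian $t$ and is central in its fundamental group.

So every loop in $\Delta^\circ$ lifts to an element of $G$ that commutes with $t$. This element acts on $S\setminus a(t)$ by the monodromy of the nodal curves with their nodes removed.

Choose an algebraic curve in $\Delta^\circ$ whose closure contains an irreducible two-nodal plane curve. The family of stable curves over it is not isotrivial, because it has a stable limit with an extra node. Make a finite base change to label the two branches at the node. The twice-punctured normalizations then form a non-isotrivial family.

A non-isotrivial holomorphic family of hyperbolic surfaces of finite type, over a Riemann surface of finite type, has infinite irreducible monodromy ([Sh]; see also [M1, §3]). An infinite irreducible subgroup of a mapping class group contains a pseudo-Anosov element [I]. This gives hypothesis 1.

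**Hypotheses 2 and 3.** We use part of Lönne's presentation of $G$ ([L]; see [Sa, §5] for this formulation). Form a graph on $\{1,\dots,d-1\}^2$ by joining vertices whose difference is
$$\pm(1,0),\qquad\pm(0,1),\qquad\text{or}\qquad\pm(1,-1).$$
Then $G$ is generated by a set $X$ of meridians indexed by the vertices. Adjacent generators satisfy the braid relation, and nonadjacent generators commute.

We first show that all ordered pairs of adjacent generators are conjugate. The two orderings of an edge are conjugate by the braid relation. Now suppose that $s,t$ are adjacent, $t,u$ are adjacent, and $s,u$ are distinct and nonadjacent. Then $stu$ conjugates $(s,t)$ to $(t,u)$. Call two such edges *linked*.

Consecutive horizontal edges in a row are linked, as are consecutive vertical edges in a column. In each unit square, the bottom edge is linked to the right edge, and the left edge is linked to the top edge. Since $d-1\ge3$, these links connect every row to column $2$ and every column to row $2$.

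The diagonal from $(i+1,j)$ to $(i,j+1)$ is linked to the edge from $(i+1,j)$ to $(i+2,j)$. It is also linked to the edge from $(i,j+1)$ to $(i-1,j+1)$. At least one of these two edges exists. So all ordered edges are conjugate.

If two adjacent generators had the same curve, then all generators would have the same curve, contradicting hypothesis 1. So the curves of adjacent generators meet once.

Let $t_0$ be the generator at $(2,2)$, and let $t_1,t_2,t_3$ be those at $(3,2),(1,3),(2,1)$. They satisfy (4). The generator at $(2,3)$ is adjacent to $t_1,t_2$ but not to $t_3$. The generator at $(1,2)$ is adjacent to $t_2,t_3$ but not to $t_1$. So the four curves are distinct, and hypotheses 2 and 3 hold.

*Proof of Theorem B.* An $n$-multisection is an $n$-sheeted cover of $U_{d,2}$, over which the universal curve has a tautological section. A section over a connected finite cover gives a lift of $\rho$ on a finite-index subgroup. By Theorem 3.1, we then obtain a lift $\hat\sigma$ on all of $G$.

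Now restrict to the Fermat orbit, as in [WC]. Take $S$ to be the curve $x_0^d+x_1^d+x_2^d=0$. Let $K\le\mathrm{SL}_3(\mathbb C)$ be the finite group of diagonal matrices that preserve $S$. The orbit map $\mathrm{SL}_3(\mathbb C)/K\to U_{d,2}$ pulls the universal curve back to $\mathrm{SL}_3(\mathbb C)\times_KS$.

Since $\mathrm{SL}_3(\mathbb C)$ is simply connected, we get a homomorphism $K\to G$. Its composite with $\rho$ is given by the action of $K$ on $S$. The image of this composite is $(\mathbb Z/d)^2$, because $\operatorname{Aut}(S)$ injects into $\operatorname{Mod}(S)$.

So the image of $K$ under $\hat\sigma$ is a finite noncyclic subgroup of $\operatorname{Mod}(S,*)$. But $\operatorname{Mod}(S,*)$ acts faithfully on the circle at infinity of $\pi_1(S)$, preserving orientation, so its finite subgroups are cyclic [FM, Chapter 5]. This is a contradiction. ∎

### Moduli of pointed curves

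*Proof of Theorem C.* Let $G=\operatorname{PMod}(S;x_1,\dots,x_r)$, let $\rho$ forget the marked points, and take the nonseparating twists as meridians.

Hypothesis 1 holds because any pure mapping class of the complement of a nonseparating curve has a representative fixing the marked points.

Since $g\ge3$, the surface $S$ contains a three-holed torus with connected complement, which we may take to miss the marked points. The four curves described in Section 5 give hypothesis 2.

The group $G$ is generated by twists about nonseparating curves that pairwise meet at most once [FM, §4.4]. It acts transitively on ordered pairs of curves meeting once. This gives hypothesis 3.

By Theorem 3.1, every lift on $\Gamma$ extends to $G$. L. Chen [LC1, Theorem 1.1] proved that, for $g\ge3$ and $r\ge0$, every lift on $G$ is conjugate by an element of $\pi_1(S)$ to one of the $r$ forgetful maps. In particular, when $r=0$ there is no lift. ∎
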